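# Global regularity of critical Schrödinger maps: subthreshold energy and large momentum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study energy-critical Schrödinger maps from $\mathbf R^2$ into $\mathbf S^2$ or $\mathbf H^2$, with smooth data and no symmetry. Let $E$, $M$ and $\mathbf P$ be the energy, mass and momentum. For the sphere, we prove global regularity for all degree-zero data with $E<8\pi$ for which $|\mathbf P|^2/M$ exceeds an absolute constant. More generally, a solution with $E<8\pi$ is global if its energy is within an absolute constant of the least energy compatible with its mass and momentum. For the hyperbolic plane this gives an open set of global smooth solutions with arbitrarily large energy. No spacetime bound or energy dispersion is assumed. The main analytic step is a continuation theorem whose smallness constant does not depend on the energy.

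## 1. Introduction

This paper concerns the Cauchy problem
$$\partial_tu=J(u)\tau(u),\qquad u(0)=u_0,\tag{1.1}$$
for maps $u(t)$ from $\mathbf R^2$ into $\mathbf S^2$ or $\mathbf H^2$. Here $\tau$ is the tension field and $J$ is rotation by $\pi/2$. On the sphere, (1.1) reads $\partial_tu=u\times\Delta u$. The energy $E=\frac12\int|\nabla u|^2dx$ is conserved and is invariant under the scaling $u\mapsto u(\lambda^2t,\lambda x)$.

Our maps tend to a point $Q$ at infinity. Let $(d,\theta)$ be geodesic polar coordinates about $Q$. Put $m=1-\cos d$ on $\mathbf S^2$ and $m=\cosh d-1$ on $\mathbf H^2$, so that the area form is $\omega=dm\wedge d\theta$. The mass and momentum
$$M=\int m\,dx,\qquad \mathbf P=\int m\nabla\theta\,dx\tag{1.2}$$
are also conserved. For maps that reach $-Q\in\mathbf S^2$, the momentum is defined by (1.3) below. Neither quantity is scale invariant, but $\kappa:=|\mathbf P|^2/M$ is.

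The *threshold conjecture* predicts global regularity for all data when the target is $\mathbf H^2$, and for $E<4\pi$ when it is $\mathbf S^2$. Its strong form replaces $4\pi$ by $8\pi$ for maps of degree zero [2, 3]. Small energy was treated by Bejenaru, Ionescu, Kenig and Tataru [1]; see [13] for other targets. Smith reached subthreshold data that are small in $\dot B^1_{2,\infty}$, first assuming an $L^4$ bound [21] and then unconditionally [22]; see also [8]. Dodson and Smith [9] showed that an $L^4$ norm controls continuation below the threshold; see also [4]. Large symmetric data are treated in [2, 3, 10], and blow-up above the threshold is constructed in [16, 18].

Subthreshold solutions need not disperse. Cooper [6] computed a family of travelling waves by minimizing $E$ at fixed $M$ and $\mathbf P$. Wei [26] and Chung and Han [5] recently constructed non-scattering solutions with $E<4\pi$. The regularity conjecture therefore cannot be proved through a global scattering bound.

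We obtain regularity without decay. We show that a singularity removes a fixed amount of energy, while it removes neither mass nor momentum. It cannot form if the solution needs nearly all of its energy to carry its momentum.

### 1.1. Preliminaries

Let $\mathcal N$ be $\mathbf S^2$ or a fixed closed oriented quotient of $\mathbf H^2$, isometrically embedded in a Euclidean space. Write $H^n_Q$ for the maps into $\mathcal N$ with $u-Q\in H^n$, and $H^\infty_Q=\bigcap_nH^n_Q$. A map into $\mathbf H^2$ belongs to $H^\infty_Q$ if $\exp_Q^{-1}u\in H^\infty$. Such maps are exactly the lifts of maps in $H^\infty_Q(\mathbf R^2;\mathcal N)$ that tend to $Q$.

Implicit constants depend only on $\mathcal N$, and **never on the energy**. Other dependence is shown by a subscript, as in $C_u$. Norms $L^p$ without subscripts are spacetime norms, and $\|\cdot\|_2$ is the norm of $L^2_x$.

Fix a smooth radial $\chi$ with $0\le\chi\le1$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Let $S_\lambda$ have symbol $\chi(\xi/\lambda)$. Put $P_0=S_1$ and $P_k=S_{2^k}-S_{2^{k-1}}$ for $k\ge1$. Finally, let $\zeta_\lambda(x)=\lambda^2\langle\lambda x\rangle^{-10}$ and $f^y=f(\cdot+y)$.

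**Theorem 1.1 (Local theory [7, 15, 23]).** *For $u_0\in H_Q^\infty(\mathbf R^2;\mathcal N)$, problem (1.1) has a unique solution in $C([-T,T];H^\infty_Q)$. The time $T>0$ depends only on $\|u_0-Q\|_{H^n}$ for a fixed $n$.*

For $v\in H^1_Q(\mathbf R^2;\mathbf S^2)$, set $q=\omega(\partial_1v,\partial_2v)$ and $\deg v=\frac1{4\pi}\int q$. Let
$$\mathcal M=\{v\in H^1_Q:\ \deg v=0,\ 0<E(v)<8\pi\}.$$
For $v\in\mathcal M$ define
$$\mathbf P_1=\int_{\mathbf R}\Big(\int_{x_2>s}q\,dx\Big)ds,\qquad \mathbf P_2=\int_{\mathbf R}\Big(\int_{x_1<s}q\,dx\Big)ds.\tag{1.3}$$
These integrals converge, by §7. They give the momentum of Papanicolaou and Tomaras [17]. By Stokes' theorem they agree with (1.2) when $v$ stays away from $-Q$. The ground state energy is
$$\mathcal E(\kappa)=\inf\{E(v):\ v\in\mathcal M,\ \kappa(v)\ge\kappa\}.$$

### 1.2. Global theory

**Theorem 1.2 (Main theorem).** *There is an absolute constant $\varepsilon_*>0$ with the following property. Let $u_0\in H^\infty_Q$ be nonconstant, and assume one of the following.*

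*(a) The target is $\mathbf S^2$, $\deg u_0=0$, $E(u_0)<8\pi$, and $E(u_0)<\mathcal E(\kappa(u_0))+\varepsilon_*$.*

*(b) The target is $\mathbf H^2$, and $E(u_0)<\kappa(u_0)+\varepsilon_*$.*

*Then (1.1) has a unique global solution $u\in C(\mathbf R;H^\infty_Q)$.*

**Proposition 1.3.** *The function $\mathcal E$ is nondecreasing and $1$-Lipschitz on $[0,\infty)$. It satisfies $\mathcal E(0)=0$ and*
$$8\pi-C\kappa^{-1/2}\le\mathcal E(\kappa)<8\pi .$$

Together these give the regularity assertion of the strong threshold conjecture for all data of large momentum.

**Corollary 1.4.** *There is an absolute constant $C_*$ such that every $u_0\in H^\infty_Q(\mathbf R^2;\mathbf S^2)$ with*
$$\deg u_0=0,\qquad E(u_0)<8\pi,\qquad|\mathbf P(u_0)|^2\ge C_*M(u_0)$$
*generates a global smooth solution.*

The conditions in (a) define a flow-invariant set, open in the $H^1$ topology. It contains all near-minimizers for $\mathcal E(\kappa)$, so its energies are dense in $(0,8\pi)$. Near $8\pi$ it contains widely separated skyrmion–antiskyrmion pairs (§7.2).

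When $\kappa>E$, these solutions do not decay. Indeed, if $\sup m=m_0<2$, then
$$|\mathbf P|^2\le M\int m|\nabla\theta|^2\le \frac{2ME}{2-m_0}.$$
Hence $\sup_xm(t,x)\ge2(1-E/\kappa)$ for all $t$.

Case (b) contains the packets $\exp_Q(\lambda^{-1}\phi(x)e^{i\lambda x_1})$, for any nonzero real $\phi\in C_c^\infty$ and large $\lambda$. Their energy tends to $\frac12\|\phi\|_2^2$, which is arbitrary, and it concentrates at the single frequency $\lambda$. Thus they lie outside the dispersed regime of [21, 22].

We do not prove the full threshold conjecture. Large data of small momentum are not covered, and $\varepsilon_*$ is not explicit. We make no claim about scattering or about Sobolev bounds that are uniform in time.

The analytic input is the following criterion.

**Theorem 1.5 (Continuation).** *There is $\varepsilon=\varepsilon(\mathcal N)>0$ with the following property. Let $T<\infty$, and let $u\in C([0,T);H^\infty_Q)$ be a null-homotopic solution of (1.1) with values in $\mathcal N$, of any energy. If*
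$$\limsup_{t\uparrow T}\|(1-S_\Lambda)\nabla u(t)\|_2<\varepsilon\tag{1.4}$$
*for some $\Lambda<\infty$, then $u$ extends smoothly beyond $T$.*

We now outline the proof.

**The gauge.** We transport a frame along the smoothing $\lambda\mapsto S_\lambda u$, projected onto the target. This is modelled on Tao's caloric gauge [24] and on Tataru's construction for wave maps [25]. It is needed only at high frequency, so it is available above the harmonic map energy.

**The large background.** Fast waves cross the low-frequency part of the map in arbitrarily short time and acquire a phase that need not be small. We keep this part of the connection in the linear operator. A theorem of Yajima [27] then gives Strichartz estimates with an absolute constant.

**The nonlinearity.** Bilinear estimates come from the identity of Planchon and Vega [19], which Smith [21] brought to Schrödinger maps. As in work of Ifrim and Tataru [11], a source term is measured by its $L^1$ product with translates of the solution.

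## 2. Gauge field equations

In §§2, 3, 5 and 6, $u$ is a nonconstant solution as in Theorem 1.5. We fix $t_1<T$ so that $\|(1-S_\Lambda)\nabla u(t)\|_2\le\varepsilon$ on $[t_1,T)$.

### 2.1. Derivative equations

Given a unit tangent field $e$ along $u$, set
$$\mathbf e=e+iJe,\qquad\psi_\alpha=\mathbf e\cdot\partial_\alpha u,\qquad A_\alpha=Je\cdot\partial_\alpha e,\qquad D_\alpha=\partial_\alpha+iA_\alpha .$$
We write $\psi=(\psi_1,\psi_2)$ and $D^2=D_1^2+D_2^2$. The standard identities (see [21, §2]) are
$$F_{\alpha\beta}:=\partial_\alpha A_\beta-\partial_\beta A_\alpha=\pm\operatorname{Im}(\psi_\alpha\bar\psi_\beta),\qquad\psi_t=iD_\ell\psi_\ell,\tag{2.1}$$
$$(iD_t+D^2)\psi_n=iF_{\ell n}\psi_\ell ,\tag{2.2}$$
where $\pm$ is the sign of the curvature. In the ambient space,
$$\nabla u=\operatorname{Re}(\psi\bar{\mathbf e}),\qquad J\nabla u=\operatorname{Re}(i\psi\bar{\mathbf e}),\qquad\partial_tu=\operatorname{div}(J\nabla u)+O(|\nabla u|^2).\tag{2.3}$$
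By the last identity, $\partial_tu$ is bounded in $H^{-2}$. Since the energy is bounded, $u(t)-Q$ converges in $L^2$ as $t\uparrow T$.

### 2.2. The choice of gauge

Write $\nabla u=g^\sharp+g^\flat$, where $g^\flat=S_\Lambda\nabla u$. Choose $\lambda_0\ge4\Lambda$ so large that $\|g^\flat\|_\infty\le\varepsilon\lambda_0$ for all times. For $\lambda\ge\lambda_0$ put
$$v_\lambda=S_\lambda u,\qquad u_\lambda=\lambda\partial_\lambda v_\lambda .$$
The function $u_\lambda$ has frequencies in $[\lambda,2\lambda]$. Plancherel's theorem and Bernstein's inequality give, at each $t\in[t_1,T)$,
$$\int_{\lambda_0}^\infty\Big(\lambda^2\|u_\lambda\|_2^2+\lambda^{-2}\|\nabla v_\lambda\|_\infty^2\Big)\frac{d\lambda}\lambda\lesssim\varepsilon^2,\qquad\|\nabla v_\lambda\|_\infty\lesssim\lambda.\tag{2.4}$$

By Poincaré's inequality, the mean oscillation of $u$ on a disc of radius $R/\lambda$ is $O(\varepsilon(1+R))$. Hence $v_\lambda$ lies within $O(\varepsilon)$ of $\mathcal N$. Let $\tilde u_\lambda$ be its nearest-point projection onto $\mathcal N$. For fixed $\lambda$ and $n$, the map $t\mapsto\tilde u_\lambda(t)$ is Lipschitz into $H^n_Q$, up to and including $t=T$.

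The map $\tilde u_{\lambda_0}(T)$ is homotopic to $u(t_1)$, hence null-homotopic. It therefore has a smooth frame which, for large $|x|$, is pulled back from the frame obtained by radial parallel transport from $Q$. The connection form of that frame vanishes at $Q$. So the pulled-back connection belongs to $W^{n,1}$ for every $n$.

Extend the frame by parallel transport, first in $t$ at $\lambda=\lambda_0$, and then in $\lambda$. Let $A^\lambda$ be the resulting connection along $\tilde u_\lambda$. For $t<T$ the frames converge smoothly, as $\lambda\to\infty$, to a frame $e$ along $u$. This is our gauge.

Integrating the curvature identity in $\lambda$ gives
$$A_\alpha=A^\lambda_\alpha+\int_\lambda^\infty B_{\alpha,\nu}\frac{d\nu}\nu,\qquad B_{\alpha,\nu}=\Omega(v_\nu)(u_\nu,\partial_\alpha v_\nu).\tag{2.5}$$
Here $\Omega$ is a fixed smooth bilinear form defined near $\mathcal N$.

For fixed $\lambda$, the curvature components along $\tilde u_\nu$, $\lambda_0\le\nu\le\lambda$, are products of two functions that are bounded in every $H^n$. Consequently, for every $n$,
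$$A^\lambda_t\ \text{is bounded, and }A^\lambda_x\text{ is Lipschitz in }t,\text{ with values in }W^{n,1},\text{ on }[t_1,T].\tag{2.6}$$

By (2.4) and (2.5), $\|A_x-A_x^{\lambda_0}\|_2\lesssim\varepsilon^2$. Rescale so that $\lambda_0\le1$ and $\|A^{\lambda_0}_x\|_{L^\infty}\le1$. Since $|\nabla\mathbf e|\lesssim|\nabla u|+|A_x|$, we obtain
$$|g^\flat|\le1,\qquad|\nabla\mathbf e|\lesssim G+1,\qquad\|G\|_{L^\infty_tL^2_x}\lesssim\varepsilon,\tag{2.7}$$
where $G=|g^\sharp|+|A_x-A_x^{\lambda_0}|$.

### 2.3. Frequency localization

For $t_0\in[t_1,T)$ define the frequency envelope
$$c_k=\sum_{j\ge0}2^{-|j-k|/4}\|P_j\psi(t_0)\|_2 .$$
It satisfies $0<c_k\le2^{|j-k|/4}c_j$.

We have $\psi=\mathbf e\cdot g^\sharp+\mathbf e\cdot g^\flat$. The first term is $O(\varepsilon)$ in $L^2_x$. By (2.7), the second is bounded in $H^1$ by $C_u$. Hence there is $K=2^{k_0}$, independent of $t_0$, such that
$$\sum_{k\ge k_0}c_k^2\lesssim\varepsilon^2 .\tag{2.8}$$

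Let $\square$ range over the unit squares of $\mathbf Z^2$. By (2.6) we may choose $a\in C_c^\infty(\mathbf R^2;\mathbf R^2)$ so close to $A_x^K(T)$ in $W^{3,1}$ that $r:=A^K_x-a$ satisfies
$$\sum_\square\|r\|_{L^\infty([t_0,T]\times\square)}\le\varepsilon\tag{2.9}$$
whenever $\delta:=T-t_0$ is small.

The number $\delta$ is chosen last. We write $o(1)$ for quantities that tend to $0$ with $\delta$ when $u$, $K$ and $a$ are fixed. All spacetime norms are taken over $I\times\mathbf R^2$, where $I=[t_0,t]$ and $t<T$. All bounds are uniform in $t$.

## 3. Function spaces and basic estimates

Set $\mathcal L=i\partial_t+(\nabla+ia)^2$.

**Lemma 3.1 (Strichartz estimate).** *If $\delta$ is sufficiently small depending on $a$, then for any $t_*\in I$*
$$\|w\|_{L^\infty_tL^2_x}+\|w\|_{L^4}\lesssim\|w(t_*)\|_2+\|\mathcal Lw\|_{L^{4/3}} .$$
*The implicit constant does not depend on $a$.*

*Proof.* We use the following theorem of Yajima [27]. Let $\mathcal A(t,x)$ be a smooth real magnetic potential. Suppose that for every $|\alpha|\ge1$, uniformly in $t\in\mathbf R$,
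$$|\partial_x^\alpha\mathcal A|+|\partial_x^\alpha\partial_t\mathcal A|\le C_\alpha,\qquad|\partial_x^\alpha\operatorname{curl}\mathcal A|\le C_\alpha\langle x\rangle^{-2}.$$
Then there are $T_0,C>0$ such that the propagator satisfies $\|U(t,s)\|_{L^1\to L^\infty}\le C/|t-s|$ for $0<|t-s|\le T_0$.

Put
$$C(a)=\limsup_{t\to0}|t|\,\|e^{it(\nabla+ia)^2}\|_{L^1\to L^\infty}.$$
We claim that $C(a)$ is bounded over $a\in C_c^\infty$. If not, choose $a_n$ with $C(a_n)>n$. The quantity $C(a)$ is unchanged by the rescaling $a\mapsto\lambda^{-1}a(\cdot/\lambda)$. Taking $\lambda$ large, we may assume that $|a_n|+|\nabla a_n|\le1$ and that $|\partial^\alpha a_n|\le\langle x\rangle^{-2}$ for $2\le|\alpha|\le n$.

The potential $\mathcal A=\sum_n\chi(t-5n)a_n(x)$ satisfies Yajima's hypotheses and equals $a_n$ for $t$ near $5n$. Thus $C(a_n)\le C$ for all $n$, a contradiction. The lemma now follows from the dispersive bound and [12]. ∎

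If $p$ is a smooth symbol adapted to $|\xi|\lesssim2^k$, then $[\mathcal L,p(-i\nabla)]$ is bounded on $L^2_x$ by $C_a$, uniformly in $k$. Since $a\in C_c^\infty$, we also have
$$\|[\mathcal L,P_k]P_jf\|_2\le C_a2^{-|j-k|}\|P_jf\|_2.\tag{3.1}$$

**Definition 3.2.** A *$k$-wave* is a function $f\in C^1(I;H^\infty)$ whose spatial Fourier transform is supported in the support of the symbol of $P_k$. Its size $[f]$ is defined by
$$[f]^2=\|f\|_{L^\infty_tL^2_x}^2+\|f\|_{L^4}^2+\sup_y\|f^y\,\mathcal Lf\|_{L^1}.$$
For a measurable function $g$, let $\|g\|_k$ be the infimum of $\sum_n\mu_n(\mathbf R^2)[f_n]$ over all pointwise bounds $|g|\le\sum_n\mu_n*|f_n|$. Here the $f_n$ are $k$-waves and the $\mu_n$ are positive measures. In estimates at frequency $2^k$ we write $g^*=|g|+2^{-k}|\nabla g|$.

The norm $\|\cdot\|_k$ is translation invariant and monotone in $|g|$, and it dominates the $L^4$ norm. A $k$-wave satisfies $\|f^*\|_k\lesssim[f]$. Vector-valued functions are treated componentwise.

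**Lemma 3.3 (Bilinear estimate and local smoothing).** *If $\delta$ is small, then*
$$\|fg\|_{L^2}\lesssim2^{-|j-k|/2}\|f\|_j\|g\|_k,\tag{3.2}$$
$$\sup_\square\|g\|_{L^2(I\times\square)}\lesssim2^{-k/2}\|g\|_k.\tag{3.3}$$

The proof is in §5.

**Proposition 3.4 (Main linear estimate).** *Let $f$ be a $k$-wave with $\mathcal Lf=P_k\mathcal G+R_1+R_2$. Suppose that $|\iint\bar g\,\mathcal G|\le b\|g^*\|_k$ for all $g$ that are smooth in $x$. If $\delta$ is small, then*
$$[f]\lesssim\|f(t_0)\|_2+b+\|R_1\|_{L^1_tL^2_x}+\|R_2\|_{L^{4/3}}.$$

*Proof.* Call the right side $Z$. For a unimodular function $\sigma(t,x)$, the function $g=P_k(\sigma f^y)$ satisfies $g^*\lesssim\zeta_{2^k}*|f^y|$. Choosing $\sigma$ suitably gives $\|f^yP_k\mathcal G\|_{L^1}\lesssim b[f]$. With Hölder's inequality and the $L^2$ energy identity, this yields
$$\|f\|^2_{L^\infty_tL^2_x}+\sup_y\|f^y\mathcal Lf\|_{L^1}\lesssim Z^2+Z[f].$$

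For the $L^4$ norm, take $\Phi\in C_c^\infty$ with $\|\Phi\|_{L^{4/3}}=1$. Solve $\mathcal Lw=\Phi$ with $w=0$ at the right endpoint of $I$. By Lemma 3.1, $w$ is $O(1)$ in $L^\infty_tL^2_x\cap L^4$. Since $\mathcal LP_kw=P_k\Phi+[\mathcal L,P_k]w$, we have $[P_kw]^2\lesssim1+C_a\delta\lesssim1$. Therefore
$$\Big|\iint f\bar\Phi\Big|\le\|f(t_0)\|_2\|w(t_0)\|_2+\Big|\iint\bar w\,\mathcal Lf\Big|\lesssim Z.$$
Thus $[f]^2\lesssim Z^2+Z[f]$, which proves the claim. ∎

## 4. Proof of Theorem 1.2

We first prove Theorem 1.5. With $A'=A_x-a$ and $V=A_t+|A_x|^2-|a|^2$, we have
$$\mathcal Lf=(iD_t+D^2)f+\mathcal Vf,\qquad\mathcal Vf:=Vf-i\big(A'\cdot\nabla f+\operatorname{div}(A'f)\big).$$
The following estimate is proved in §6.

**Proposition 4.1.** *Let $C_1\ge1$, put $\gamma=C_1\varepsilon$, and assume $\gamma\le1$. Suppose that on $I$*
$$[P_k\psi]\le C_1c_k\qquad(k\ge0).\tag{4.1}$$
*Then $\|\psi\|_{L^4}\lesssim\gamma+o(1)$. Moreover, for every $j$-wave $f$ and every $g$,*
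$$\Big|\iint\bar g\,\mathcal Vf\Big|\lesssim\eta\,2^{-|j-k|/3}[f]\,\|g^*\|_k,\qquad\eta:=\gamma^2+\varepsilon+o(1).\tag{4.2}$$

### 4.1. Closing the bootstrap

Assume (4.1). Let $\phi\in C^1(I;H^\infty)$ solve
$$(iD_t+D^2)\phi=W\phi+\Phi,$$
where the matrix $W$ satisfies $\|W\|_{L^2}\lesssim\eta$. Then
$$\mathcal LP_k\phi=P_k(\mathcal V\phi+W\phi)+[\mathcal L,P_k]\phi+P_k\Phi .$$
Decompose $\phi=\sum_jP_j\phi$. We estimate $\mathcal V$ by (4.2), $W$ by (3.2), and the commutator by (3.1). Proposition 3.4 then gives an absolute $C_0\ge1$ such that
$$[P_k\phi]\le C_0\Big(\|P_k\phi(t_0)\|_2+\|P_k\Phi\|_{L^{4/3}}+\eta\sum_j2^{-|j-k|/3}[P_j\phi]\Big).\tag{4.3}$$

By (2.2) this applies to $\phi=\psi$, with $\Phi=0$ and $|W|\lesssim|\psi|^2$. Since $\sum_j2^{-|j-k|/3}c_j\lesssim c_k$, we obtain
$$[P_k\psi]\le C_0(1+CC_1\eta)c_k .$$
Set $C_1=4C_0$. Choose $\varepsilon$ small, depending only on $\mathcal N$, and then choose $\delta$ small. The bound (4.1) improves to $[P_k\psi]\le2C_0c_k$.

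The quantity $\sup_k[P_k\psi]/c_k$ is continuous in the right endpoint of $I$. This holds because $c_k\ge2^{-k/4}c_0$, while $\psi$ is smooth before time $T$. The quantity is at most $1$ when $I=\{t_0\}$. Hence (4.1) holds on $[t_0,t]$ for every $t<T$.

### 4.2. Higher regularity and de-gauging

Take $\ell^2$ norms in (4.3) with $W=0$, and absorb the last term. The Littlewood–Paley inequality gives
$$\|\phi\|_{L^\infty_tL^2_x}+\|\phi\|_{L^4}\lesssim\|\phi(t_0)\|_2+\|(iD_t+D^2)\phi\|_{L^{4/3}}.\tag{4.4}$$

Let $D^{(n)}\psi$ denote the covariant spatial derivatives of order $n$. Commuting derivatives through (2.2) and using (2.1), we find
$$|(iD_t+D^2)D^{(n)}\psi|\le C_n\sum_{n_1+n_2+n_3=n}|D^{(n_1)}\psi|\,|D^{(n_2)}\psi|\,|D^{(n_3)}\psi|.$$
We show by induction that $D^{(n)}\psi\in L^\infty_tL^2_x\cap L^4$ on $[t_0,T)$. The terms with every $n_i<n$ are in $L^{4/3}$ by the inductive hypothesis. The others are bounded by $C_n|\psi|^2|D^{(n)}\psi|$. Divide $[t_0,T)$ into finitely many intervals on which $\|\psi\|_{L^4}$ is small depending on $n$. Apply (4.4) up to each successive endpoint, absorbing the contribution of the last interval. This completes the induction.

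The inequality $|\nabla|f||\le|Df|$ and Sobolev embedding now bound each $D^{(n)}\psi$ in $L^2_x\cap L^\infty_x$. By (2.3) and the Gauss formula, ordinary derivatives of $u$ are sums of products of these quantities with bounded coefficients. Thus $u-Q$ is bounded in every $H^n$ on $[t_0,T)$. Theorem 1.1 extends $u$ beyond $T$, and Theorem 1.5 is proved. ∎

It remains to verify (1.4) under the hypotheses of Theorem 1.2. Reversing the orientation of the target reverses time, so it suffices to consider a finite maximal time $T>0$.

### 4.3. The hyperbolic plane

Equation (1.1) gives
$$\omega(\partial_tu,\partial_\ell u)=-\partial_n\Big(\partial_\ell u\cdot\partial_nu-\tfrac12\delta_{\ell n}|\nabla u|^2\Big).\tag{4.5}$$
The left side equals $\partial_t(m\partial_\ell\theta)-\partial_\ell(m\partial_t\theta)$, so $\mathbf P$ is conserved. The mass is conserved because $\partial_tm+\operatorname{div}(m(m+2)\nabla\theta)=0$.

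Put $\xi_0=\mathbf P/M$. Since $|\nabla u|^2=|\nabla d|^2+m(m+2)|\nabla\theta|^2$, completing the square gives
$$E-\kappa=\int\Big(\tfrac12|\nabla d|^2+m|\nabla\theta-\xi_0|^2+\tfrac12m^2|\nabla\theta|^2\Big)dx.\tag{4.6}$$

Let $X=\chi(m)\partial_\theta$, a smooth compactly supported vector field on $\mathbf H^2$. Write $\nabla u=\xi_0\otimes X(u)+Z$. Then
$$|Z|^2=|\nabla d|^2+m(m+2)|\nabla\theta-\chi(m)\xi_0|^2.$$
This is bounded by a constant times the integrand in (4.6). For $m\le1$ and $m\ge2$ the bound is immediate. For $1\le m\le2$, use $|\xi_0|\le|\nabla\theta-\xi_0|+|\nabla\theta|$.

Project $u$ to $\mathcal N$. In the ambient space, the gradient of $X(u)$ is $O(|\nabla u|)$. Hence, at every time,
$$\|(1-S_\Lambda)\nabla u\|_2\lesssim(E-\kappa)^{1/2}+\Lambda^{-1}|\xi_0|E^{1/2}.$$
For small $\varepsilon_*$ and large $\Lambda$, this gives (1.4). The projected map is null-homotopic, so it extends beyond $T$, and so does its lift. This proves (b).

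### 4.4. The sphere

The following lemma is proved in §7.

**Lemma 4.2.** *The momentum is conserved by smooth solutions in $\mathcal M$. If $v_n\in\mathcal M$, $\sup_nE(v_n)<8\pi$, and $v_n-v\to0$ in $L^2$, then $\deg v=0$. If also $v\not\equiv Q$, then $\mathbf P(v_n)\to\mathbf P(v)$.*

By §2.1, $u(t)$ converges in $L^2$, and weakly in $H^1$, to a map $u^*$ as $t\uparrow T$. Since $M=\frac12\|u-Q\|_2^2$ is conserved, $M(u^*)=M(u_0)>0$. By Lemma 4.2, $u^*\in\mathcal M$ and $\mathbf P(u^*)=\mathbf P(u_0)$. Therefore $E(u^*)\ge\mathcal E(\kappa(u_0))$.

Weak convergence and conservation of energy now give
$$\lim_{t\uparrow T}\|\nabla u(t)-\nabla u^*\|_2^2=2\big(E(u_0)-E(u^*)\big)<2\varepsilon_* .$$
Suppose $2\varepsilon_*\le\varepsilon^2$. Since $\|(1-S_\Lambda)\nabla u^*\|_2\to0$ as $\Lambda\to\infty$, condition (1.4) holds for large $\Lambda$. This contradicts the maximality of $T$ and proves (a). ∎

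## 5. Local smoothing and bilinear Strichartz

We prove Lemma 3.3. By Minkowski's inequality, (3.2) follows once we show that
$$\sup_y\|f^yg\|_{L^2}\lesssim2^{(j-k)/2}[f][g]\tag{5.1}$$
for a $j$-wave $f$ and a $k$-wave $g$ with $j\le k$. Normalize $[f]=[g]=1$.

If $2^k\le100\cdot2^j$, use the $L^4$ norms. If $2^k\le100(1+\|a\|_\infty)$, Bernstein's inequality bounds the left side by $C\delta^{1/2}2^j$, which suffices for small $\delta$. We may therefore assume that neither condition holds.

Use smooth multipliers to split $g$ into two $k$-waves, with Fourier supports in $\{|\xi_1|\ge2^{k-2}\}$ and $\{|\xi_2|\ge2^{k-2}\}$. Each has size $O(1)$, by the commutator bound in §3. By symmetry we treat only the first. We rename $f^y$ as $f$; it satisfies the same bounds with $a^y$ in place of $a$.

In this section, $D$ denotes $\nabla+ia^y$ when applied to $f$, and $\nabla+ia$ when applied to $g$. Let $\phi\in\{f,g\}$ and $F=(i\partial_t+D^2)\phi$. Define the following functions of $(t,x_1)$:
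$$\rho_\phi=\int|\phi|^2dx_2,\qquad p_\phi=\int\operatorname{Im}(\bar\phi D_1\phi)\,dx_2,\qquad\sigma_\phi=\int|D_1\phi|^2dx_2 .$$
The local balance laws, integrated in $x_2$, are
$$\partial_t\rho_\phi+2\partial_1p_\phi=2\int\operatorname{Im}(\bar\phi F)\,dx_2,$$
$$\partial_tp_\phi+\partial_1\big(2\sigma_\phi-\tfrac12\partial_1^2\rho_\phi\big)=\int\Big(2\operatorname{Re}(\bar FD_1\phi)-\partial_1\operatorname{Re}(\bar\phi F)+O\big(\|\nabla a\|_\infty|\phi||D\phi|\big)\Big)dx_2 .$$

Consider the interaction functional
$$\mathcal I(t)=\iint_{s<s'}\big(\rho_f(s)p_g(s')-p_f(s)\rho_g(s')\big)\,ds\,ds' .$$
Since $\|D\phi\|_2\lesssim2^k$, we have $|\mathcal I|\lesssim2^k$. Differentiating in time gives
$$\begin{aligned}\mathcal I'&=\int\big(2\rho_f\sigma_g+2\sigma_f\rho_g-4p_fp_g+\partial_1\rho_f\,\partial_1\rho_g\big)dx_1+\mathcal R\\&=2\iiint\big|\overline{D_1f}(x_1,z)\,g(x_1,x_2)+\bar f(x_1,z)\,D_1g(x_1,x_2)\big|^2dz\,dx_2\,dx_1+\mathcal R,\end{aligned}\tag{5.2}$$
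where $\mathcal R$ collects the source terms.

We claim that $\int_I|\mathcal R|\,dt\lesssim2^k$.

- A mass source is $O(1)$ in $L^1$. It is multiplied by a primitive of $p_f$ or $p_g$, which is $O(2^k)$.
- A momentum source is multiplied by a primitive of $\rho_f$ or $\rho_g$. This primitive is $O(1)$, and its derivative is $O(2^k)$ by Bernstein's inequality. So the term $\partial_1\operatorname{Re}(\bar\phi F)$ contributes $O(2^k)$ after integration by parts.
- Writing $\partial_1\phi$ as a convolution gives $\|FD_1\phi\|_{L^1}\lesssim2^k\sup_y\|\phi^yF\|_{L^1}\lesssim2^k$.
- The magnetic term contributes $O(\delta\|\nabla a\|_\infty2^k)$.

This proves the claim for small $\delta$.

Let $H=\bar f(x_1,z)g(x_1,x_2)$. Its $x_1$-frequency is at least $2^{k-3}$. The expression inside the modulus in (5.2) differs from $\partial_1H$ by at most $2\|a\|_\infty|H|$. By Plancherel's theorem, its $L^2$ norm is therefore $\gtrsim2^k\|H\|_2$. Integrating (5.2) in time yields
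$$\iint\rho_f\rho_g\,dx_1dt\lesssim2^{-k}.$$
Bernstein's inequality in $x_2$ gives $\sup_{x_2}|f|^2\lesssim2^j\rho_f$, and (5.1) follows.

For (3.3), fix a time-independent Schwartz function $f$ with spectrum in the unit disc and with $|f|\ge1$ on a unit square. It is a $0$-wave with $[f]\lesssim1$ when $\delta$ is small. Apply (3.2) to its translates. ∎

## 6. Estimates for the connection

We prove Proposition 4.1. Put $\beta_k=C_1c_k$. For real $\lambda\ge1$, write $\beta(\lambda)=\beta_k$ when $2^k\le\lambda<2^{k+1}$. By (2.8),
$$\sup_{\lambda\ge K}\beta(\lambda)^2+\int_K^\infty\beta(\lambda)^2\frac{d\lambda}\lambda\lesssim\gamma^2 .$$
Bernstein's inequality for $S_K\psi$ and the square function estimate for the remainder give
$$\|\nabla u\|_{L^4}=\|\psi\|_{L^4}\lesssim\gamma+\delta^{1/4}K^{1/2}E^{1/2}=:\tilde\gamma.\tag{6.1}$$
This is the first assertion of the proposition.

### 6.1. From the derivative fields to the map

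Define
$$\|f\|_{Y_k}=\sup\{\|fg\|_{L^2}:\ \|g\|_k\le1\}.$$
By (3.2) and (4.1), $\|P_j\psi\|_{Y_k}\lesssim2^{(j-k)/2}\beta_j$ for all $j$ and $k$.

Both $Y_k$ and $L^4$ are translation invariant and monotone in $|f|$. In either space, the maps $f\mapsto\zeta_\lambda*|f|$ and $f\mapsto(\zeta_\lambda*|f|^2)^{1/2}$ are bounded uniformly in $\lambda$.

**Lemma 6.1.** *Let $w$ be $\nabla u$ or $J\nabla u$. For all $n,k\ge0$,*
$$\|P_nw\|_{L^4}\lesssim\beta_n,\qquad\|P_nw\|_{Y_k}\lesssim2^{(n-k)/2}\beta_n .$$

*Proof.* By (2.3), it suffices to estimate $\sum_jP_n(\bar{\mathbf e}P_j\psi)$. When $|j-n|\ge3$, we may replace $\bar{\mathbf e}$ by its projection $\mathbf e'$ to frequencies comparable to $\nu=2^{\max(j,n)}$. By (2.7),
$$|\mathbf e'|\lesssim\nu^{-1}\zeta_\nu*(G+1).$$

For $j\le n+2$, boundedness of $\mathbf e$ gives the $Y_k$ bound $2^{(j-k)/2}\beta_j$. For $|j-n|\le2$, it also gives the $L^4$ bound $\beta_j$.

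For $j\le n-3$, use $\|\zeta_\nu*G\|_{L^4_x}\lesssim\nu^{1/2}$ and $\|P_j\psi\|_{L^4_tL^\infty_x}\lesssim2^{j/2}\beta_j$. These give the $L^4$ bound $2^{(j-n)/2}\beta_j$.

For $j\ge n+3$, the Cauchy–Schwarz inequality gives
$$|P_n(\mathbf e'P_j\psi)|\lesssim(\zeta_{2^n}*|\mathbf e'|^2)^{1/2}(\zeta_{2^n}*|P_j\psi|^2)^{1/2}\lesssim2^{n-j}(\zeta_{2^n}*|P_j\psi|^2)^{1/2}.$$
The resulting bounds are $2^{n-j}\beta_j$ in $L^4$ and $2^{(n-j)/2}2^{(n-k)/2}\beta_j$ in $Y_k$.

In each case the sum over $j$ is controlled using $\beta_j\le2^{|j-n|/4}\beta_n$. ∎

For $\lambda\ge K$ put
$$h_\lambda=\lambda|u_\lambda|+|\nabla u_\lambda|,\qquad l_\lambda=|\nabla v_\lambda|+\lambda^{-1}|\nabla^2v_\lambda|.$$
Lemma 6.1 and (6.1) imply
$$\|h_\lambda\|_{L^4}\lesssim\beta(\lambda),\qquad\|l_\lambda\|_{L^4}\lesssim\tilde\gamma,\qquad\|h_\lambda\|_{Y_k}+\|l_\lambda\|_{Y_k}\lesssim(2^{-k}\lambda)^{1/2}\beta(\lambda).\tag{6.2}$$
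By (2.4) and (2.5),
$$\lambda|B_{x,\lambda}|+|\nabla B_{x,\lambda}|\lesssim h_\lambda l_\lambda.\tag{6.3}$$

### 6.2. The electric potential

We show that $\|V\|_{L^2}\lesssim\eta$. By (3.2), this gives (4.2) for the term $Vf$.

By (2.6), $a$ and $A^K_x$ are $o(1)$ in $L^4$, and $A^K_t$ is $o(1)$ in $L^2$. At each time, (2.4), (2.5) and Cauchy–Schwarz give
$$\|A_x-A^K_x\|_{L^4_x}\lesssim\varepsilon\Big(\int_K^\infty\|h_\lambda\|_{L^4_x}^2\frac{d\lambda}\lambda\Big)^{1/2}.$$
Hence $\|A_x-A_x^K\|_{L^4}\lesssim\varepsilon\gamma$.

For the time component, (2.3), (2.5) and (2.7) give
$$|A_t-A^K_t|\lesssim\int_K^\infty\lambda^{-1}h_\lambda\Big(|S_\lambda\operatorname{div}(J\nabla u)|+\zeta_\lambda*|g^\sharp|^2+1\Big)\frac{d\lambda}\lambda .$$
We estimate the three terms in $L^2$.

By Lemma 6.1, $\|S_\lambda\operatorname{div}(J\nabla u)\|_{L^4}\lesssim\lambda\beta(\lambda)$. So the first term contributes $O(\gamma^2)$.

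The second term is bounded pointwise by a constant times
$$\Big(\sup_\lambda h_\lambda\Big)\,\big(|x|^{-1}*|g^\sharp|^2\big).$$
The first factor is dominated by the Hardy–Littlewood maximal function of $\nabla u$. By the Hardy–Littlewood–Sobolev inequality, the second factor has $L^4$ norm $\lesssim\|g^\sharp\|_{L^\infty_tL^2_x}\|g^\sharp\|_{L^4}$. The product is therefore $O(\varepsilon\tilde\gamma^2)$ in $L^2$.

The third term is $o(1)$, because $\|h_\lambda\|_{L^2}\lesssim\delta^{1/2}\varepsilon$.

### 6.3. The magnetic potential

Let $\mu=2^{\min(j,k)}$ and $\nu=2^{\max(j,k)}$, and normalize $[f]=\|g^*\|_k=1$. For a real vector field $B$, set
$$\Theta(B)=\iint B\cdot(\bar g\nabla f-f\nabla\bar g).$$
The remaining part of (4.2) is $|\Theta(A')|$, where
$$A'=r+\int_K^\infty B_{x,\lambda}\frac{d\lambda}\lambda.$$

We may estimate $\Theta$ directly, or first integrate by parts to move the derivative onto the factor of lower frequency. This gives
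$$|\Theta(B)|\lesssim\iint\nu|B|f^*g^*,\qquad|\Theta(B)|\lesssim\iint\big(\mu|B|+|\operatorname{div}B|\big)f^*g^*.\tag{6.4}$$

For $r$ we use the second bound. By (2.9) and (3.3),
$$\iint\mu|r|f^*g^*\lesssim\varepsilon\mu(\mu\nu)^{-1/2}.$$
By (2.6), $\|\operatorname{div}r\|_{L^2}=o(1)$. With (3.2), we obtain $|\Theta(r)|\lesssim(\varepsilon+o(1))(\mu/\nu)^{1/2}$.

For $B_{x,\lambda}$ we use (6.2), (6.3) and (3.2) in three ranges.

If $\lambda\ge\nu$, the first bound in (6.4) gives
$$|\Theta(B_{x,\lambda})|\lesssim\frac\nu\lambda\|h_\lambda\|_{L^4}\|l_\lambda\|_{L^4}\|f^*g^*\|_{L^2}\lesssim\frac\nu\lambda\,\tilde\gamma^2\Big(\frac\mu\nu\Big)^{1/2}.$$

If $\mu\le\lambda<\nu$, the second bound gives, in the same way,
$$|\Theta(B_{x,\lambda})|\lesssim\tilde\gamma^2\Big(\frac\mu\nu\Big)^{1/2}.$$

If $\lambda<\mu$, we use the second bound and pair the factors differently:
$$|\Theta(B_{x,\lambda})|\lesssim\frac\mu\lambda\|h_\lambda f^*\|_{L^2}\|l_\lambda g^*\|_{L^2}\lesssim\frac\mu\lambda\cdot\frac{\lambda}{(\mu\nu)^{1/2}}\beta(\lambda)^2=\Big(\frac\mu\nu\Big)^{1/2}\beta(\lambda)^2 .$$

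Integration against $d\lambda/\lambda$ over $[K,\infty)$ gives a total of
$$O\Big(\tilde\gamma^2(\mu/\nu)^{1/2}\big(1+\log(\nu/\mu)\big)\Big)=O\big(\eta\,2^{-|j-k|/3}\big).$$
This completes the proof of Proposition 4.1. ∎

## 7. Momentum on the sphere

### 7.1. Proof of Lemma 4.2

We treat $\mathbf P_1$; the argument for $\mathbf P_2$ is the same. For $v\in H^1_Q$ put
$$\mathcal A(s)=\int_{x_2>s}q\,dx,\qquad\Gamma_s=v(\cdot,s).$$
For almost every $s$ we have $\Gamma_s-Q\in H^1(\mathbf R)$, and the closure of the image of $\Gamma_s$ omits some point $p$. Let $\alpha_p$ be a smooth primitive of $\omega$ on $\mathbf S^2\setminus\{p\}$ that vanishes at $Q$. Then
$$\mathcal A(s)\equiv\int\Gamma_s^*\alpha_p\pmod{4\pi}.\tag{7.1}$$
For smooth maps that equal $Q$ outside a disc, this is Stokes' theorem. Such maps are dense in $H^1_Q$ [20], and Fubini's theorem gives the general case. Density also shows that $\deg v\in\mathbf Z$.

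**A pointwise bound.** For $v\in\mathcal M$ we claim that
$$|\mathcal A(s)|\lesssim\frac{w(s)}{8\pi-E},\qquad w(s):=\int|\Gamma_s-Q|\,|\Gamma_s'|\,dx_1.\tag{7.2}$$
Since $\int q=0$ and $\int|q|\le E$, we have $|\mathcal A|\le E/2$. This proves (7.2) when $w(s)\ge c(8\pi-E)$, for any fixed $c>0$.

Suppose that $w(s)<c(8\pi-E)$ with $c$ small. Since $\sup|\Gamma_s-Q|^2\le2w(s)$, the curve stays in the hemisphere about $Q$. Taking $\alpha_{-Q}=m\,d\theta$, we find
$$\Big|\int\Gamma_s^*\alpha_{-Q}\Big|\le Cw(s)<4\pi-E/2.$$
The two sides of (7.1) then differ by less than $4\pi$, so they are equal. This proves (7.2).

By Cauchy–Schwarz, the integrals in (1.3) converge absolutely, and
$$|\mathbf P|\lesssim\frac{(ME)^{1/2}}{8\pi-E}.\tag{7.3}$$

**Conservation.** For a smooth solution, (4.5) gives
$$\partial_t\mathcal A(s)=\int_{x_2=s}\omega(\partial_tu,\partial_1u)\,dx_1=-\partial_s\int_{x_2=s}\partial_1u\cdot\partial_2u\,dx_1.$$
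Integrating in $s$ and $t$ shows that $\mathbf P_1$ is conserved.

**Weak continuity.** We use the loss of energy under concentration of degree, as in Lions [14]. Let $v_n\to v$ be as in the lemma. It suffices to argue along a subsequence, so we may assume that $\Gamma_{n,s}-\Gamma_s\to0$ in $L^2(\mathbf R)$ for almost every $s$.

Fix such an $s$, and take any further subsequence along which $\|\Gamma_{n,s}'\|_2$ is bounded. By Fatou's lemma, one exists for almost every $s$. Along it, the curves converge uniformly and weakly in $H^1$. By (7.1), after one more extraction,
$$\mathcal A_n(s)\to\mathcal A(s)+4\pi k\qquad\text{for some }k\in\mathbf Z.$$

On any half-plane $H$, the functionals
$$\tfrac12\int_H|\partial_1v\pm v\times\partial_2v|^2=\int_H\big(\tfrac12|\nabla v|^2\mp q\big)$$
are lower semicontinuous under our convergence. Thus, on each half-plane, the energy lost in the limit is at least the absolute change in $\int_Hq$. This change is $4\pi|k|$ on $\{x_2>s\}$ and $4\pi|k+\deg v|$ on $\{x_2<s\}$. Since $E(v)\ge4\pi|\deg v|$, we conclude that
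$$8\pi>4\pi\big(|\deg v|+|k|+|k+\deg v|\big).$$
The sum in parentheses is even, so $k=\deg v=0$.

It follows that, for each $R$, the function $\mathcal A_n-\mathcal A$ multiplied by the indicator of $\{s:\|\Gamma'_{n,s}\|_2\le R\}$ tends to zero almost everywhere. The complementary set has measure $O(R^{-2})$. Hence $\mathcal A_n\to\mathcal A$ locally in measure.

Finally, (7.2) gives, for every measurable $S\subset\mathbf R$,
$$\int_S|\mathcal A_n|\,ds\le C\|v_n-Q\|_{L^2(\mathbf R\times S)},$$
with $C$ independent of $n$ and $S$. Since $v_n-Q$ converges in $L^2$, the functions $\mathcal A_n$ are uniformly integrable and tight. Thus $\mathcal A_n\to\mathcal A$ in $L^1$. ∎

### 7.2. Proof of Proposition 1.3

Monotonicity and $\mathcal E(0)=0$ are immediate. The lower bound follows from (7.3), which gives $\kappa\lesssim(8\pi-E)^{-2}$ on $\mathcal M$.

For the upper bound, use the stereographic coordinate $z$ in which $Q$ is the origin. For small $\rho>0$, consider the reflected pair
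$$z(x)=\frac{\rho}{|x_1|+ix_2-1}.$$
This map has degree zero and is conformal on each of the half-planes $\{\pm x_1>0\}$. The image of each half-plane omits the disc with diameter $[-\rho,0]$, whose spherical area is at least $\rho^2$. So the energy is at most $8\pi-2\rho^2$.

Multiplying $z$ by $\chi(x/R)$ changes the energy by $O(\rho^2R^{-2})$. For a large absolute constant $R$, we obtain maps in $\mathcal M$ with $M\lesssim\rho^2\log(1/\rho)$. As $\rho\to0$, their densities $q$ are supported in a fixed disc and converge to $4\pi(\delta_{(1,0)}-\delta_{(-1,0)})$. Hence $|\mathbf P|\to8\pi$ and $\kappa\to\infty$. This proves $\mathcal E(\kappa)<8\pi$ for every $\kappa$.

It remains to prove $\mathcal E(\kappa+s)\le\mathcal E(\kappa)+s$. We may assume that the right side is less than $8\pi$. Suppose first that $\kappa>0$, and take a near-minimizer $v$ for $\mathcal E(\kappa)$. By density and Lemma 4.2, we may take $v=Q$ outside a disc, at the cost of arbitrarily small changes in $E$ and $\kappa$.

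Put $\xi_0=\mathbf P(v)/M(v)$. In a disjoint region insert the packet
$$\exp_Q\big(R^{-1}\phi((x-x_R)/R)e^{i\xi_0\cdot x}\big),$$
where $\phi\in C_c^\infty$ is real. As $R\to\infty$, its mass, momentum and energy tend to $\mu$, $\mu\xi_0$ and $\mu|\xi_0|^2$, where $\mu=\frac12\|\phi\|_2^2$. Therefore $E$ and $\kappa$ both increase by $\mu|\xi_0|^2$ in the limit. Choosing this number slightly larger than $s$ proves the inequality. When $\kappa=0$, use the packet alone, with any $\xi_0\neq0$. ∎

Corollary 1.4 follows by choosing $C_*$ so large that $\mathcal E(C_*)+\varepsilon_*\ge8\pi$.
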